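# Multiple Dirichlet series for the sixth and eighth moments of Dirichlet $L$-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the moments of Dirichlet $L$-functions, averaged over even primitive characters, over moduli up to $Q$, and along the critical line with a fixed weight. We show that the eighth moment is $Q^2\mathcal P(\log Q)+O(Q^2(\log\log Q)^{72})$, where $\mathcal P$ is the polynomial of degree $16$ predicted by Conrey, Farmer, Keating, Rubinstein and Snaith. This confirms every coefficient of $\mathcal P$ except the constant term; only the leading one was known. For the smoothed sixth moment we obtain the error term $O(Q^{3/2+\varepsilon})$ that their conjecture implies. Both results are unconditional.

**Contents.** 1. Introduction. 2. Notation. 3. Preliminaries. 4. The multiple Dirichlet series. 5. A reciprocity formula. 6. Continuation. 7. Residues. 8. Applications.

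## 1 Introduction

In this paper we continue analytically a multiple Dirichlet series attached to the $2k$-th moment of Dirichlet $L$-functions, for $k=3,4$. From the continuation we deduce the lower order terms of the eighth moment, and the conjectured error term for the sixth moment on average over the modulus.

We begin with the conjecture. For an even primitive character $\chi$ modulo $q>1$, we have
$$\Lambda(\tfrac12+z,\chi):=(q/\pi)^{z/2}\,\Gamma(\tfrac14+\tfrac z2)\,L(\tfrac12+z,\chi)=\epsilon_\chi\Lambda(\tfrac12-z,\bar\chi),\qquad|\epsilon_\chi|=1 .$$
Write $\mathbf a=(a_1,\dots,a_{2k})=(\alpha_1,\dots,\alpha_k,\beta_1,\dots,\beta_k)$, and put
$$\delta(\mathbf a)=\tfrac12\sum_i(\alpha_i-\beta_i),\qquad G(\mathbf a)=\pi^{-\delta(\mathbf a)}\prod_i\Gamma(\tfrac14+\tfrac{\alpha_i}2)\Gamma(\tfrac14-\tfrac{\beta_i}2).$$
For any character $\chi$, let
$$L(\chi;\mathbf a)=\prod_iL(\tfrac12+\alpha_i,\chi)L(\tfrac12-\beta_i,\bar\chi)=\sum_{m,n}A(m)B(n)\chi(m)\bar\chi(n),$$
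where $A(m)=\sum_{m_1\cdots m_k=m}\prod m_i^{-1/2-\alpha_i}$ and $B(n)=\sum_{n_1\cdots n_k=n}\prod n_i^{-1/2+\beta_i}$. When $\chi$ is even and primitive,
$$\Lambda(\chi;\mathbf a):=q^{\delta(\mathbf a)}G(\mathbf a)L(\chi;\mathbf a)=\epsilon_\chi^{-k}\prod_{j=1}^{2k}\Lambda(\tfrac12+a_j,\chi)\tag{1.1}$$
is entire and symmetric in $\mathbf a$. Let $\sum^\flat$ run over the $\varphi^\flat(q)$ even primitive characters modulo $q$, and let $\mathbf a+\xi$ be obtained by adding $\xi$ to every coordinate. The moment and its diagonal term are
$$M_q(\mathbf a)={\sum_\chi}^{\flat}\int_{\mathbb R}\Lambda(\chi;\mathbf a+it)\,dt,\qquad D_q(\mathbf a)=q^{\delta(\mathbf a)}\int_{\mathbb R}G(\mathbf a+it)\,dt\sum_{(n,q)=1}A(n)B(n),$$
the last sum being continued meromorphically. For a $k$-element subset $I\subset\{1,\dots,2k\}$, let $\mathbf a_I$ be $\mathbf a$ with the coordinates in $I$ placed first. The function
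$$T_q(\mathbf a)=\varphi^\flat(q)\sum_ID_q(\mathbf a_I)$$
is holomorphic near $\mathbf a=\mathbf 0$. The conjecture of [CFKRS], in the form of [CIS, Conjecture 2], predicts that
$$M_q(\mathbf a)=T_q(\mathbf a)+O(q^{1/2+\varepsilon})\qquad(a_j\ll1/\log q).\tag{1.2}$$

Huxley [Hu] bounded the sixth and eighth moments sharply on average over $q\le Q$. Conrey, Iwaniec and Soundararajan [CIS] proved the smooth average of (1.2) over $q\asymp Q$ for $k=3$, with error $O(Q^{19/10+\varepsilon})$. The $t$-integral was later removed in [CLMR2], with a smaller saving. For the cuspidal $\mathrm{PGL}_3$ analogue, the exponent $7/4$ was recently obtained in [CKLT].

For $k=4$, the conjectured main term is
$$\sum_{1<q\le Q}T_q(\mathbf 0)=Q^2\mathcal P(\log Q)+o(Q^2),\tag{1.3}$$
with $\mathcal P$ of degree $16$. Its leading term was established by Chandee and Li [CL] under GRH, and unconditionally by Chandee, Li, Matomäki and Radziwiłł [CLMR1]. In both works the error is $O(Q^2(\log Q)^{15+\varepsilon})$.

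Our first result gives the next fifteen terms.

**Theorem 1.1.** — *For $Q\ge100$,*
$$\sum_{1<q\le Q}{\sum_\chi}^{\flat}\int_{\mathbb R}|\Lambda(\tfrac12+it,\chi)|^8\,dt=Q^2\mathcal P(\log Q)+O\big(Q^2(\log\log Q)^{72}\big).$$

Our second result is the estimate that one would get by summing (1.2) over $q$.

**Theorem 1.2.** — *Let $k=3$, and let $\Psi$ be smooth and supported in $[1,2]$. For every $\varepsilon>0$ there is $\rho>0$ such that, uniformly for $|a_j|\le\rho$ and $Q\ge2$,*
$$\sum_q\Psi(q/Q)M_q(\mathbf a)=\sum_q\Psi(q/Q)T_q(\mathbf a)+O_{\varepsilon,\Psi}(Q^{3/2+\varepsilon}).$$
*Moreover, $\sum_{q>1}M_q(\mathbf 0)q^{-v}$ continues meromorphically to $\Re v>3/2$, with no pole other than $v=2$.*

**Remark 1.1.** We do not confirm the constant term of $\mathcal P$. As in [CIS, CL, CLMR1], the integral over $t$ is essential to our argument.

We now outline the proofs. The series $\sum M_q(\mathbf a)q^{-v}$ is symmetric in $\mathbf a$. The switch to the complementary divisor, used in [CIS, CL, CLMR1], supplies one more relation, which we state as an exact formula (Proposition 5.3). As in [CLMR1], its dual side is bounded by the hybrid large sieve. We combine these relations by Bochner's tube theorem, following [BFH, DGH]; see also [Ce]. The symmetry then produces all $\binom{2k}k$ main terms from the diagonal one.

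The symmetry holds for primitive characters, while the reciprocity formula involves all characters. We pass back and forth between the two families by means of twists. This recursion is an idea of Young [Yo], also used by Diaconu and Whitehead [DW]. Iterating it gives Theorem 1.2.

For $k=4$, one step shows that the error term is $O(Q^2(\log Q)^C)$ for shifts with real parts as large as $c/\log\log Q$. Its Fourier transform in the shifts is therefore essentially supported in a ball of radius $O((\log\log Q)^2)$. After multiplication by a Vandermonde determinant, the large sieve bounds this transform by $O(Q^2)$, with no logarithm. For quadratic twists, lower order terms at the limit of the large sieve were found in [SS, JST]; shifts of size $1/\log\log Q$ occur in [JST].

**Concluding remark.** The permutations of $\mathbf a$ and the reflection in Proposition 5.3 generate the Weyl group of $E_6$ if $k=3$, and of $E_7^{(1)}$ if $k=4$. In the affine case the group fixes $v$, so these relations alone cannot reach $\Re v<2$. For $E_6$, the hyperplane $v=3/2$ is the reflection of a polar hyperplane. A secondary term of size about $Q^{3/2}$ is thus conceivable, but we do not prove that one occurs.

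## 2 Notation

Throughout, $k\in\{3,4\}$, $p$ is a prime, and $C$ is a constant that may change from line to line. Real parts of all parameters stay in a bounded set, on which constants may depend.

Our variables are $s=(\mathbf a,v,u)\in\mathbb C^{2k+2}$. With $\mathbf e=(1,\dots,1,-1,\dots,-1)$, we put
$$w=v-\delta(\mathbf a),\qquad\mathbf a'=\mathbf a+\tfrac{w-1}2\,\mathbf e,\qquad x=\min_i\min(\Re\alpha_i,-\Re\beta_i),\qquad x'=x+\tfrac{\Re w-1}2 .$$
Both $x$ and $x'$ are concave functions of $\Re s$. We identify an open subset of $\mathbb R^n$ with the tube above it, so inequalities defining a region refer to real parts. We use five convex regions:
$$\begin{aligned}
\Omega_0&:\ v>2+\tfrac12\textstyle\sum_j|a_j|,\quad u>0;\\
\Omega_1&:\ x>0,\quad w>\tfrac54,\quad u>\tfrac9{10};\\
\Omega_2&:\ x>\tfrac12,\quad x'>\tfrac12,\quad u>\tfrac9{10};\\
\Omega_3&:\ x'>0,\quad-\tfrac1{100}<w<0,\quad w+u>1;\\
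\Omega_4&:\ x'>0,\quad w<1,\quad(k-2)w<2kx',\quad u>\tfrac9{10}.
\end{aligned}$$
Note that $\Omega_3\subset\Omega_4$. When $x>0$, the first condition of $\Omega_0$ reads $w>2$.

In an estimate on one of these regions, $\eta\in(0,1]$ is any number such that the defining inequalities hold with $\eta$ to spare. We write $\mathcal N=(1+|s|)/\eta$.

We also set
$$P=\prod_I\big(v-2-\delta(\mathbf a_I)\big),\qquad R(\mathbf a)=\prod_{i,j}(\alpha_i-\beta_j-1),\qquad\Delta(\mathbf a)=\prod_{i<j}(a_i-a_j).$$
The polynomial $P$ is divisible by $(w-2)R(\mathbf a')$, since $\alpha_i'-\beta_j'-1$ is the factor obtained by exchanging $\alpha_i$ and $\beta_j$.

A *twist* is a pair $\ell=(\ell_1,\ell_2)$ of positive integers, and $|\ell|=\ell_1\ell_2$. Twists are multiplied componentwise. We fix $\kappa=0.51$.

## 3 Preliminaries

### 3.1 Tube domains

A holomorphic function on $\Omega$ is *moderate* if it is $O((1+|s|)^C)$ above each compact subset of $\Omega$. A family $(f_\ell)$ is *moderate* if the functions $|\ell|^{-\kappa}f_\ell$ satisfy such bounds uniformly in $\ell$.

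**Lemma 3.1.** — *(a) A function or family that is moderate on the union of two intersecting convex open sets extends moderately to their convex hull.*

*(b) Let $f$ be moderate on a convex open set, and suppose $|f|\le M(1+|s|)^C$ above finitely many of its points. Then $f\ll M(1+|s|)^C$ above their convex hull. The implied constant depends only on $C$ and on a bound for these points.*

*Proof.* Above a bounded set, $\theta(s)=r^2-\sum s_j^2$ has positive real part and size $\asymp(1+|s|)^2$, if $r$ is large. Part (b) is the three lines theorem for $f\theta^{-C/2}$.

By Bochner's theorem [Hö, Theorem 2.5.10], a holomorphic function $g$ on a connected tube extends to its convex hull. The extension takes no new value $c$, as one sees by extending $1/(g-c)$. Apply this to $f\theta^{-C}$ above connected, relatively compact open subsets of the union. This gives (a). ∎

By (a), anything moderate on a convex open set has a largest convex open set to which it extends moderately.

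**Lemma 3.2.** — *Let $g$ be a product of $d$ affine functions of $\mathbf a$, with linear parts among $\pm(a_i-a_j)$ and $\delta(\mathbf a_I)$. If $f$ is holomorphic on the closed polydisc of radius $r$ about $\mathbf a$, then $f(\mathbf a)\ll_dr^{-d}\sup|gf|$, the supremum being over the polydisc.*

*Proof.* On the line $\mathbf a+z(2^{-1},\dots,2^{-2k})$ we have $g=c\prod(z-z_j)$ with $|c|\gg_d1$. On $|z|=r$ we have $|z-z_j|=|r-\bar z_jz/r|$. Apply the maximum principle to $f\prod(r-\bar z_jz/r)$. ∎

### 3.2 Mean values

Let $\sum^*$ run over all primitive characters. We use the large sieve inequalities ([IK, Theorem 7.13] and [Ga])
$$\sum_{q\le Q}{\sum_\chi}^*\Big|\sum_{n\le N}b_n\chi(n)\Big|^2\ll(Q^2+N)\sum|b_n|^2,\tag{3.1}$$
$$\sum_{q\le Q}{\sum_\chi}^*\int_{-T}^T\Big|\sum_{n\le N}b_n\chi(n)n^{-it}\Big|^2dt\ll(Q^2T+N)\sum|b_n|^2\qquad(T\ge1).\tag{3.2}$$
The next lemma is standard; compare [CLMR1, Proposition 3.2].

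**Lemma 3.3.** — *Uniformly for $\sigma\ge\frac12$, $0<\eta\le1$ and $T\ge2$,*
$$\sum_{q>1}{\sum_\chi}^*\int_{\mathbb R}\frac{|L(\sigma+it,\chi)|^{2k}}{(q(1+|t|))^{2+\eta}}\,dt\ll\eta^{-C},\qquad\int_1^T|\zeta(\sigma+it)|^{2k}dt\ll(T+T^{k(1-\sigma)})(\log T)^C .$$

*Proof.* Restrict to dyadic ranges $q\asymp Q$ and $1+|t|\asymp T$, with $|t|\ge1$ if $q=1$. For $\sigma\ge1$ the $L$-functions are $O(\log 2QT)$.

For $\sigma\le1$, use the approximate functional equation [IK, Theorem 5.3] and separate variables by Mellin inversion. Up to logarithms, $|L(\sigma+it,\chi)|$ is then bounded by averages of sums $N^{-\sigma}|\sum_{n\asymp N}b_n\chi(n)n^{-it}|$. Here $b_n\ll1$ is independent of $\chi$ and $t$, and the weights decay rapidly once $N>(QT)^{1/2}$.

Applying (3.2) to the $k$-th powers of these sums bounds the moment by
$$\big(Q^2T+(QT)^{k(1-\sigma)}\big)(\log 2QT)^C.$$
Both claims follow, since $k(1-\sigma)\le2$. ∎

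For $b>0$ put
$$K(\eta,b)=\sup_n\,n^{-\eta/2}\prod_{p\mid n}(1+p^{-b})(1+C/p)<\infty.$$
If $b\ge\frac12$, only primes $p\ll\eta^{-2}$ can contribute a factor larger than $1$. If also $b\ge1-1/\log(2/\eta)$, these primes satisfy $p^{-b}\ll1/p$. Hence
$$K(\eta,b)\ll\eta^{-1}\qquad\text{if }\ b\ge\max\big(\tfrac12,\,1-1/\log(2/\eta)\big).\tag{3.3}$$

### 3.3 Principal characters

Write $\zeta(\mathbf a)=\prod_i\zeta(\frac12+\alpha_i)\zeta(\frac12-\beta_i)$, and let $\zeta_p(\mathbf a)$ be its Euler factor. For $x>0$ and $|\Re\xi|\le\frac12$, we have $|\zeta_p(\mathbf a+\xi)^{-1}|\le4^k$.

**Lemma 3.4.** — *Let $\Omega\subset\{x>0\}$ be convex and open, and suppose it meets $\{x>\frac12\}$. Let $f(\xi)$ be holomorphic for $|\Re\xi|\le\frac12$ and for parameters in $\Omega$. Suppose the tails of*
$$J=\int_{\mathbb R}f(it)\zeta(\mathbf a+it)\,dt$$
*converge absolutely and locally uniformly on $\Omega$. Then $R(\mathbf a)J$ continues holomorphically from $x>\frac12$ to $\Omega$. With $T=1+|\mathbf a|$, it satisfies*
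$$R(\mathbf a)J\ll(T+1/x)^C\Big(\sup_{|\Re\xi|\le1/2,\ |\Im\xi|\le T}|f(\xi)|+\int_{|t|\ge T}|f(it)\zeta(\mathbf a+it)|\,dt\Big).$$

*Proof.* The resultant of $g_1(\xi)=\prod(\xi+\alpha_i-\frac12)$ and $g_2(\xi)=\prod(\xi+\beta_j+\frac12)$ is $\pm R(\mathbf a)$. Thus $R=U_1g_1+U_2g_2$, with $U_1,U_2$ polynomials in $\xi$ and $\mathbf a$. Insert this in the integral over the segment $[-iT,iT]$.

The poles of $g_1(\xi)\zeta(\mathbf a+\xi)$ have real part at least $x-\frac12$. For $x>\frac12$ we may therefore replace the segment, in the first term, by the path with corners $-\frac12\pm iT$. In the second term we likewise use the path with corners $\frac12\pm iT$.

For all $x>0$, the poles stay at distance at least $\min(x,1)$ from the new paths. This gives the continuation and the bound. By the identity theorem, the continuation does not change when $T$ is increased. ∎

## 4 The multiple Dirichlet series

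Put
$$g(r)=\prod_{p\mid r}(1-p^{-u}),\qquad\gamma(r)=\frac{r\,g(r)}{\varphi(r)}.$$
Thus $\gamma=1$ when $u=1$. Allowing $u$ to vary will make the dual sum in Section 5 converge. For an even character $\chi$, set
$$I_\ell(\chi)=\chi(\ell_1)\bar\chi(\ell_2)\int_{\mathbb R}G(\mathbf a+it)L(\chi;\mathbf a+it)(\ell_1/\ell_2)^{-it}\,dt .$$
We define
$$Z_\ell=\sum_{q>1}\frac{\gamma(q)}{q^w}{\sum_\chi}^{\flat}I_\ell(\chi),\qquad Z^{\rm np}_\ell=\sum_r\frac{\gamma(r)}{r^w}\sum_{\substack{\chi\bmod r\\ \text{even, nonprincipal}}}I_\ell(\chi).$$
By (1.1), $Z_\ell$ is symmetric in $\mathbf a$ for fixed $v$ and $u$.

**Lemma 4.1.** — *The series $Z_\ell$ converges absolutely on $\Omega_0$, and there $Z_\ell\ll\eta^{-C}K(\eta,\Re u)$.*

*Proof.* The functional equation gives $|\Lambda(\frac12-\sigma+it,\chi)|=|\Lambda(\frac12+\sigma+it,\chi)|$. By (1.1), Stirling's formula and the AM–GM inequality,
$$Z_\ell\ll\sum_j\sum_{q>1}\frac{|\gamma(q)|}{q^{2+\eta}}{\sum_\chi}^\flat\int_{\mathbb R}e^{-|t|}\,\big|L(\tfrac12+|\Re a_j|+it,\chi)\big|^{2k}dt .$$
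Now apply Lemma 3.3 with $\eta/2$. ∎

**Lemma 4.2.** — *Let $\Omega\subset\Omega_1$ be convex and open, and suppose it meets $\Omega_0$. If one of the families $(PZ_\ell)$, $(PZ_\ell^{\rm np})$ extends moderately to $\Omega$, so does the other. In that case, at every point of $\Omega$,*
$$\sup_\ell|\ell|^{-\kappa}|PZ_\ell|\asymp\sup_\ell|\ell|^{-\kappa}|PZ^{\rm np}_\ell| .$$

*Proof.* For a twist $j=(j_1,j_2)$, let $e_d(j)$ be the coefficient of $\prod_pX_p^{\operatorname{ord}_pj_1}Y_p^{\operatorname{ord}_pj_2}$ in
$$\prod_{p\mid d}\Big(\big(1+(\gamma(p)-1)X_pY_p\big)\prod_i(1-p^{-1/2-\alpha_i}X_p)(1-p^{-1/2+\beta_i}Y_p)\Big).$$
Let $\chi\bmod r$ induce $\chi_d\bmod rd$. Substituting $X_p=\chi(p)p^{-it}$ and $Y_p=\bar\chi(p)p^{it}$, we find
$$\gamma(rd)I_\ell(\chi_d)=\mathbf 1_{(d,|\ell|)=1}\,\gamma(r)\sum_je_d(j)I_{\ell j}(\chi).$$
Sorting characters by conductor gives the first identity below, and Möbius inversion gives the second:
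$$Z_\ell^{\rm np}=\sum_{(d,|\ell|)=1}\frac1{d^w}\sum_je_d(j)Z_{\ell j},\qquad Z_\ell=\sum_{(d,|\ell|)=1}\frac{\mu(d)}{d^w}\sum_je_d(j)Z^{\rm np}_{\ell j}.$$
On $\Omega_1$ we have $|\gamma(p)-1|\le4p^{-0.9}$, so
$$\sum_j|e_d(j)||j|^\kappa\le\prod_{p\mid d}(1+4p^{0.12})(1+p^{0.01})^{8}\ll d^{0.21}.$$
All rearrangements are thus justified on $\Omega_0\cap\Omega_1$. Since $\Re w>1.25$ on $\Omega_1$, the two identities give the continuation and the bounds. ∎

For $x>\frac12$, let $Z^{\rm pr}_\ell$ be defined like $Z_\ell^{\rm np}$, but with the principal character modulo each $r\ge1$. Put
$$\Phi(y)=\int_{\mathbb R}G(\mathbf a+it)y^{-it}dt,\qquad Z^{\rm di}_\ell=\frac{\Phi(1)}2\sum_{m\ell_1=n\ell_2}A(m)B(n)\sum_{(r,m\ell_1)=1}g(r)r^{1-w}.$$

**Lemma 4.3.** — *The functions $R(\mathbf a)Z_\ell^{\rm pr}$ and $(w-2)Z^{\rm di}_\ell$ continue holomorphically to $\Omega_1$, and are $O(|\ell|^\kappa\mathcal N^C)$ there.*

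*Proof.* For the first function, apply Lemma 3.4 with
$$f(\xi)=G(\mathbf a+\xi)(\ell_1/\ell_2)^{-\xi}\sum_{(r,|\ell|)=1}\gamma(r)r^{-w}\prod_{p\mid r}\zeta_p(\mathbf a+\xi)^{-1}.$$
The sum over $r$ is bounded. The factor $G$ decays exponentially, and its poles are at distance at least $x$ from the strip $|\Re\xi|\le\frac12$.

In the second function, the sum over $r$ equals
$$\frac{\zeta(w-1)}{\zeta(w+u-1)}\prod_{p\mid m\ell_1}\frac{1-p^{1-w}}{1-p^{1-w-u}}.$$
Here $\Re(w+u-1)>1.15$, and each factor of the product has modulus at most $4$. Writing $e=(m,n)$, the remaining sum is
$$\ll|\ell|^\varepsilon\sum_ed_k(e)^24^{\omega(e)}e^{-1-2x}\ll|\ell|^\varepsilon\eta^{-C}.\qquad∎$$

## 5 A reciprocity formula

Given $m$ and $n$, write $m\ell_1=cm_0$ and $n\ell_2=cn_0$ with $(m_0,n_0)=1$. By orthogonality of even characters, on $\Omega_0\cap\Omega_2$ we have
$$Z^{\rm np}_\ell+Z^{\rm pr}_\ell-Z^{\rm di}_\ell=W_\ell:=\frac12\sum_\pm\sum_{\substack{m,n\\ m_0\pm n_0\ne0}}A(m)B(n)\,\Phi\Big(\frac{m_0}{n_0}\Big)\sum_{\substack{r\mid m_0\pm n_0\\(r,c)=1}}g(r)r^{1-w}.\tag{5.1}$$
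A contour shift gives $\Phi(y)\ll\min(y,1/y)^x$. Hence, on $\Omega_2$, the product of $\Phi$ and the inner sum is $\ll(m_0n_0)^\varepsilon\big(1+(m_0n_0)^{(1-\Re w)/2}\big)$. So each $W_\ell$ converges absolutely and is moderate on $\Omega_2$.

We now pass to the complementary divisor. For $N\ge1$,
$$\sum_{r\mid N,\ (r,c)=1}g(r)r^{1-w}=N^{1-w}\sum_{h\mid N}\lambda_c(h),\tag{5.2}$$
where
$$\lambda_c(h)=h^{w-1}\prod_{p\mid h,\ p\nmid c}(1-p^{1-w-u})\prod_{p\mid(h,c)}(1-p^{1-w}).$$
To check this, take $N=p^j$ and $Y=p^{w-1}$. The left side times $Y^j$ is $Y^j$ if $p\mid c$, and is $Y^j+(1-p^{-u})(1+\dots+Y^{j-1})$ otherwise. In both cases the successive differences in $j$ are $\lambda_c(p^j)$.

For $\Re w<1$ and a character $\psi$ modulo $h$, put
$$\Phi_\pm(y)=\Phi(y)\,|y^{1/2}\pm y^{-1/2}|^{1-w},\qquad\widehat\Phi_\pm(\xi)=\int_0^\infty\Phi_\pm(y)\,y^\xi\,\frac{dy}y,$$
$$\mathcal D(\psi,\xi)=\sum_{m,n}A(m)B(n)(m_0n_0)^{(1-w)/2}\lambda_c(h)\,\psi(m_0)\bar\psi(n_0)\,(m_0/n_0)^{-\xi}.$$

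**Lemma 5.1.** — *On $\Omega_4$, and for $|\Re\xi|\le\frac12$, the function $\widehat\Phi_\pm(\xi)$ is holomorphic and is $O(\mathcal N^C(1+|\xi|)^{\Re w-2})$.*

*Proof.* Move the contour defining $\Phi$ to $\Re(it)=\pm(\frac12+x-\frac\eta2)$. Any fixed derivative of $\Phi(e^y)$ is then $\ll\mathcal N^Ce^{-(1/2+x-\eta/2)|y|}$. Since $x'\ge\eta$, any fixed derivative of $\Phi_\pm(e^y)e^{y\Re\xi}$ is $\ll\mathcal N^Ce^{-\eta|y|/2}$ for $|y|\ge1$.

Near $y=0$, the function $\Phi_+(e^y)$ is smooth, and $\Phi_-(e^y)$ is $|y|^{1-w}$ times a smooth function. In the latter case, cut off the range $|y|\ll(1+|\xi|)^{-1}$ smoothly and estimate it trivially. Repeated integration by parts handles everything else. ∎

**Lemma 5.2.** — *We have*
$$\mathcal D(\psi,\xi)=|\ell|^{(1-w)/2}\,h^{w-1}\,L(\psi;\mathbf a'+\xi)\,\mathcal E(\psi,\xi),$$
*where $\mathcal E$ is holomorphic on $\Omega_4$ for $|\Re\xi|\le\frac12$, and*
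$$\mathcal E(\psi,\xi)\ll\eta^{-C}|\ell|^{|\Re\xi|+\varepsilon}\prod_{p\mid h}\big(1+p^{1-\Re(w+u)}\big)(1+C/p).$$

*Proof.* Let $A',B'$ be the coefficients attached to $\mathbf a'$. Since $m_0n_0=mn|\ell|/c^2$,
$$A(m)B(n)(m_0n_0)^{(1-w)/2}=|\ell|^{(1-w)/2}A'(m)B'(n)\,c^{w-1}.$$
Thus $\mathcal E$ is an Euler product $\prod\mathcal E_p$. Fix $p$, and put $l_i=\operatorname{ord}_p\ell_i$ and $Y=p^{w-1}$. Let $c_0=1$ and $c_e=Y^e-Y^{e-1}$ for $e\ge1$. Then $|c_e|\le2$, and the $p$-part of $c^{w-1}$ is $\sum_{e\le\operatorname{ord}_pc}c_e$.

Suppose $p\nmid h$, and let $z=\psi(p)p^{-\xi}$. Put $X_i=zp^{-1/2-\alpha_i'}$ and $X_i^*=z^{-1}p^{-1/2+\beta'_i}$. With $\mathrm h_n$ the complete symmetric polynomials, define
$$t_e(\mathbf X)=\prod_i(1-X_i)\sum_{n\ge e}\mathrm h_n(\mathbf X)=1-\prod_i(1-X_i)\sum_{n<e}\mathrm h_n(\mathbf X),$$
so that $t_e=1$ for $e\le0$. Then
$$\mathcal E_p=z^{l_1-l_2}\sum_{e\ge0}c_e\,t_{e-l_1}(\mathbf X)\,t_{e-l_2}(\mathbf X^*).$$
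For $e\ge1$, the polynomial $t_e$ has only monomials of degree at least $e$, and the absolute values of its coefficients sum to $O(e^k)$. Also $|X_i|,|X_j^*|<1$ and $|X_iX_j^*|\le p^{-1-2x'}$. It follows that $\mathcal E_p=1+O(p^{-1-2x'})$ if $l_1=l_2=0$. In general $\mathcal E_p\ll|z|^{l_1-l_2}(1+l_1+l_2)^C$.

If $p\mid h$, only the terms with $p\nmid m_0n_0$ survive, and
$$\mathcal E_p=\mathbf 1_{l_1=l_2=0}\,(1-p^{1-w-u})+\sum_{e\ge\max(1,l_1,l_2)}c_e\,A'(p^{e-l_1})B'(p^{e-l_2}).$$
The last sum is $O(1/p)$ if $l_1=l_2=0$, and $O((1+l_1+l_2)^C)$ in general. Multiplying the local bounds proves the lemma. ∎

**Proposition 5.3.** — *On $\Omega_2\cap\Omega_3$,*
$$W_\ell=\frac1{4\pi}\sum_\pm\sum_{h\ge1}\frac1{\varphi(h)}\sum_{\psi\bmod h}\psi(\mp1)\int_{\mathbb R}\widehat\Phi_\pm(it)\,\mathcal D(\psi,it)\,dt.\tag{5.3}$$
*Let $W_\ell^{\rm np}$ and $W^{\rm pr}_\ell$ be the contributions of the nonprincipal and the principal characters.*

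*(a) The series $W_\ell^{\rm np}$ converges absolutely on $\Omega_3$, and is $O\big(|\ell|^\kappa\mathcal N^CK(\eta,\Re(w+u-1))\big)$ there.*

*(b) The function $R(\mathbf a')W^{\rm pr}_\ell$ continues holomorphically to $\Omega_4$, and is $O(|\ell|^{1-\Re w/2+\varepsilon}\mathcal N^C)$ there.*

Thus (5.3) relates a moment at $(\mathbf a,w)$ to a moment at $(\mathbf a',2-w)$.

*Proof.* Insert (5.2) in (5.1), and use
$$\Phi(m_0/n_0)\,|m_0\pm n_0|^{1-w}=(m_0n_0)^{(1-w)/2}\,\Phi_\pm(m_0/n_0).$$
As $\Phi_-(1)=0$, the excluded terms may be restored. Since $(m_0,n_0)=1$, the condition $h\mid m_0\pm n_0$ is detected by $\varphi(h)^{-1}\sum_\psi\psi(\mp m_0)\bar\psi(n_0)$. Mellin inversion now gives (5.3). Everything converges absolutely, because $x'>\frac12$ and $\sum_h|\lambda_c(h)|\ll c^\varepsilon$ for $\Re w<0$ and $\Re u>1$.

(a) On $\Omega_3$ we have $(1-\Re w)/2<0.505$. By Lemmas 5.1 and 5.2,
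$$W^{\rm np}_\ell\ll|\ell|^\kappa\mathcal N^CK(\eta,\Re(w+u-1))\sum_h\ \sum_{\psi\text{ nonprincipal}}\int_{\mathbb R}\frac{|L(\psi;\mathbf a'+it)|}{(h(1+|t|))^{2+\eta/2}}\,dt .$$
Replacing $\psi$ by its primitive character, of conductor $h/d$, costs a factor $4^{k\omega(d)}$. This is summable against $d^{-2}$. The claim follows from the AM–GM inequality, a translation in $t$, and Lemma 3.3.

(b) We have $W_\ell^{\rm pr}=\int f(it)\zeta(\mathbf a'+it)\,dt$, where, with $\psi_h$ the principal character modulo $h$,
$$f(\xi)=\frac{|\ell|^{(1-w)/2}}{4\pi}\big(\widehat\Phi_+(\xi)+\widehat\Phi_-(\xi)\big)\sum_h\frac{h^{w-1}}{\varphi(h)}\,\mathcal E(\psi_h,\xi)\prod_{p\mid h}\zeta_p(\mathbf a'+\xi)^{-1}.$$
On $\Omega_4$, the sum over $h$ is
$$\ll\eta^{-C}|\ell|^{1/2+\varepsilon}\prod_p\big(1+Cp^{\Re w-2}+Cp^{-1-\Re u}\big)\ll\eta^{-C}|\ell|^{1/2+\varepsilon}.$$
Hence $f(\xi)\ll|\ell|^{1-\Re w/2+\varepsilon}\mathcal N^C(1+|\xi|)^{\Re w-2}$. We also have $\Re w-1\le-\eta$ and
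$$\Re w-2+k(\tfrac12-x')\le(2-\tfrac k2)(\Re w-1)-\tfrac\eta2\le-\tfrac\eta2 .$$
So Lemma 3.3 bounds the tails of the integral. Now apply Lemma 3.4 with $\mathbf a'$ in place of $\mathbf a$. ∎

## 6 Continuation

Let $\mathcal C\supset\Omega_0$ be the largest convex open set to which the family $(PZ_\ell)$ extends moderately. It is stable under permutations of $\mathbf a$. Put
$$U=\Omega_1\cap\{|a_j|<\tfrac14\text{ for all }j\}.$$
On $U$ we have $|R(\mathbf a)|\gg1$.

**Proposition 6.1.** — *Let $s_0\in\mathcal C\cap U$ and $s_1\in\Omega_3$ be real points, with $w>k/2$ at $s_0$. If $0<\tau<1$ and $s_\tau:=(1-\tau)s_0+\tau s_1$ lies in $U$, then $s_\tau\in\mathcal C$.*

*Proof.* Let $F_\ell$, $F^{\rm np}_\ell$, $F_\ell^{\rm pr}$ be the products of $PR(\mathbf a)$ with $W_\ell$, $W_\ell^{\rm np}$, $W_\ell^{\rm pr}$. By (5.1) and Lemmas 4.2 and 4.3, the family $(F_\ell)$ is moderate on $\mathcal C\cap\Omega_1$. Each $F_\ell$ is moderate on $\Omega_2$, and also on $\Omega_3$ by Proposition 5.3. Since $\Omega_2$ meets the other two sets, Lemma 3.1(a) extends each $F_\ell$ moderately to the convex hull of all three.

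It remains to control the dependence on $\ell$. The bound for $F^{\rm pr}_\ell$ is too large at $s_1$, so we estimate this term at an intermediate point. Choose $b\in(\tau,1)$ such that $w=0.99$ at $s_b$.

The concave functions $x'$ and $2kx'-(k-2)w$ are positive at $s_1$. They are positive at $s_0$ too, because there $2kx'>k(w-1)>(k-2)w$. Hence the segment $[s_b,s_1]$ lies in $\Omega_4$. The function $F^{\rm np}_\ell=F_\ell-F^{\rm pr}_\ell$ is therefore moderate near this segment.

Let $\Re s=s_\tau$. Put
$$s(z)=s+(z-\tau)(s_1-s_0),\qquad d\nu=\frac{e^{(z-\tau)^2}\,dz}{2\pi i\,(z-\tau)}.$$
Apply Cauchy's formula in the strip $0\le\Re z\le b$, and then move the nonprincipal part from $\Re z=b$ to $\Re z=1$. This gives
$$F_\ell(s)=\int_{(1)}F_\ell^{\rm np}(s(z))\,d\nu+\int_{(b)}F^{\rm pr}_\ell(s(z))\,d\nu-\int_{(0)}F_\ell(s(z))\,d\nu.\tag{6.1}$$
Each term is $O(|\ell|^\kappa(1+|s|)^C)$; for the middle one, note that $1-0.99/2<\kappa$. These bounds are uniform under small translations of $s_0$ and $s_1$. So $(F_\ell)$ is moderate on a small ball in $U$ about $s_\tau$.

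By Lemma 3.1(b), $(F_\ell)$ is moderate on the convex hull of this ball and $\mathcal C\cap U$. There we may divide by $R(\mathbf a)$. Then (5.1) and Lemmas 4.3 and 4.2 show that $(PZ_\ell)$ is moderate on the same set. This set lies in $\mathcal C$, by maximality. ∎

We now specialize to
$$Z(\mathbf a,v):=Z_{(1,1)}(\mathbf a,v,1)=\sum_{q>1}M_q(\mathbf a)q^{-v}.$$
Let $\mathcal C_1$ be the largest convex open set, containing the slice $u=1$ of $\mathcal C$, to which $PZ$ extends moderately. It is stable under permutations of $\mathbf a$. It is stable under increasing $v$, since it contains a ray in that direction. A contour shift gives $M_q(\mathbf a+\xi)=M_q(\mathbf a)$, so it is also stable under $\mathbf a\mapsto\mathbf a+\xi$.

**Corollary 6.2.** — *If $k=3$, then $(\mathbf 0,v)\in\mathcal C_1$ for every $v>\frac32$.*

*Proof.* The point $(\mathbf 0,2,1)$ is in the closure of $\Omega_0$. Suppose that $(\mathbf 0,v,1)\in\overline{\mathcal C}$ with $\frac32<v\le2$. Join this point to $(\mathbf e/8,4,1)\in\Omega_0\cap U$. This shows that it is a limit of points $s_0\in\mathcal C\cap U$ with $w>\frac32$.

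The point $(\mathbf e/2,\frac32,1)$ has $w=x'=0$, and is a limit of points $s_1\in\Omega_3$. Take $\tau=\frac1{10}$. Then $s_\tau$ tends to
$$(\mathbf e/20,\,v_1,\,1),\qquad v_1-\tfrac32=\tfrac9{10}(v-\tfrac32).$$
This point has $w=\frac9{10}v>\frac54$, so it lies in $U$. By Proposition 6.1, it lies in $\overline{\mathcal C}$. By symmetry so does $(-\mathbf e/20,v_1,1)$, and by convexity so does $(\mathbf 0,v_1,1)$.

Iterating, we get $(\mathbf 0,\frac32,1)\in\overline{\mathcal C}$. The claim follows, because $\mathcal C$ is convex and open and contains $(\mathbf 0,v,1)$ for all $v>2$. ∎

**Corollary 6.3.** — *Let $k=4$, let $\eta>0$ be small, and put $\tau=1/(3\log(2/\eta))$. The points with $|\Re a_j|\le\tau/4$ and $\Re v=2+5\eta$ lie in $\mathcal C_1$. At these points $PZ\ll\mathcal N^C$, uniformly in $\eta$.*

*Proof.* Take
$$s_0=\Big(\eta\,\mathbf e,\ 2+5\eta,\ \frac{1-3\tau}{1-\tau}\Big),\qquad s_1=\Big(\frac{1+3\eta}2\,\mathbf e,\ 2+5\eta,\ 3\Big).$$
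At $s_0$ we have $w=2+\eta$. At $s_1$ we have $w=-\eta$ and $x'=\eta$. Along the segment, $8x'-2w=10\eta$. Thus $s_0\in\Omega_0\cap\Omega_1$, $s_1\in\Omega_3$ and $s_b\in\Omega_4$, each with $\eta$ to spare. By (3.3), both factors $K$ that occur are $O(1/\eta)$.

Formula (6.1) now gives $F_\ell\ll|\ell|^\kappa\mathcal N^C$ above $s_\tau$, since its kernel costs only $O(1/\tau)$. Hence $PZ\ll\mathcal N^C$ there, by Lemmas 4.3 and 4.2. We have $s_\tau=(x_\tau\mathbf e,2+5\eta,1)$ with $x_\tau\ge\tau/2$.

The permutations of $x_\tau\mathbf e$ are the vertices of the polytope $\{|a_j|\le x_\tau,\ \sum a_j=0\}$. Lemma 3.1(b) extends the bound to this polytope. Its translates along $(1,\dots,1)$ cover the cube $|a_j|\le\tau/4$. ∎

## 7 Residues

Put
$$\Delta_0=\prod_{i,j}(\alpha_i-\beta_j),\qquad S(\mathbf a,v)=\sum_{q>1}\varphi^\flat(q)D_q(\mathbf a)q^{-v}.$$
Let $\mathcal B_p=\sum_{e\ge0}A(p^e)B(p^e)$, and let $\mathcal Z=\prod_{i,j}\zeta(1+\alpha_i-\beta_j)$ have Euler factors $\mathcal Z_p$. Then
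$$\sum_{(n,q)=1}A(n)B(n)=\mathcal Z\prod_{p\nmid q}\frac{\mathcal B_p}{\mathcal Z_p}\prod_{p\mid q}\frac1{\mathcal Z_p},\qquad\frac{\mathcal B_p}{\mathcal Z_p}=1+O(p^{-2-4x}).\tag{7.1}$$
Thus $\Delta_0D_q$ is holomorphic for $x>-\frac1{20}$, and
$$\Delta_0D_q(\mathbf a)\ll(1+|\mathbf a|)^Cq^{\Re\delta(\mathbf a)}\prod_{p\mid q}(1+Cp^{-1-2x}).\tag{7.2}$$
For $|\Re a_j|<\frac1{20}$, the function $\Delta T_q$ is holomorphic and antisymmetric. So $T_q$ itself is holomorphic there. Lemma 3.2, with $r\asymp1/\log q$, gives
$$T_q(\mathbf 0)\ll q(\log q)^C.\tag{7.3}$$

**Lemma 7.1.** — *The function $(w-2)\Delta_0S$ is moderate on $\{x>-\frac1{20},\ w>\frac54\}$.*

*Proof.* We have $\varphi^\flat(q)=\frac12\varphi^*(q)+O(1)$, where $\varphi^*$ counts primitive characters. By (7.2), the $O(1)$ term gives an absolutely convergent series. For the rest, note that
$$\sum_{q\ge1}\frac{\varphi^*(q)}{q^w}\prod_{p\nmid q}\mathcal B_p=\zeta(w-1)\,\mathcal Z\prod_p\frac{\mathcal B_p-(\mathcal B_p-1)p^{1-w}-2p^{-w}+p^{-2w}}{\mathcal Z_p}.$$
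The factors of the last product are $1+O(p^{-1.15})$. ∎

**Proposition 7.2.** — *The function*
$$Z^{\rm err}(\mathbf a,v)=Z(\mathbf a,v)-\sum_IS(\mathbf a_I,v)=\sum_{q>1}\big(M_q(\mathbf a)-T_q(\mathbf a)\big)q^{-v}$$
*is holomorphic and moderate on $\mathcal C_2:=\mathcal C_1\cap\{v>\frac32,\ |a_j|<\frac1{20}\text{ for all }j\}$.*

*Proof.* For $x>\frac12$ and $\Re w>2$,
$$Z-S=\sum_{m\ne n}A(m)B(n)\Phi(m/n)\sum_{q>1}q^{-w}{\sum_\chi}^\flat\chi(m)\bar\chi(n).$$
By orthogonality and Möbius inversion, the character sum has modulus at most $\sum_\pm\sum_{r\mid(q,m\pm n)}r$. Hence $Z-S$ is holomorphic and moderate on $\{x>\frac12,\ w>\frac54\}$. By Lemma 7.1, this region lies in $\mathcal C_1$.

Now $P\Delta(Z-S)$ is holomorphic on the convex set $\mathcal C_1\cap\{x>-\frac1{20},\ w>\frac54\}$, which contains $\mathcal C_2$. It vanishes on the part of the hyperplane $w=2$ where $x>\frac12$. It therefore vanishes on the whole section by that hyperplane. Each of the other terms $P\Delta S(\mathbf a_I,v)$ retains the factor $w-2$ of $P$.

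Thus $P\Delta Z^{\rm err}$ is moderate on $\mathcal C_2$ and vanishes on $w=2$. Being antisymmetric, it vanishes on every hyperplane of $P\Delta=0$. These hyperplanes are distinct, so $Z^{\rm err}$ is holomorphic. It is moderate by Lemma 3.2. ∎

In the same way, $P\sum_IS(\mathbf a_I,v)$ is moderate for $|\Re a_j|<\frac1{20}$ and $\Re v>\frac32$. Thus $\sum T_q(\mathbf 0)q^{-v}$ continues to $\Re v>\frac32$, with polynomial growth and no pole except $v=2$. Together with (7.3), a smoothed Perron formula gives (1.3) with a power saving.

## 8 Applications

Let $\Psi$ be smooth with compact support in $(0,\infty)$, and let $\widetilde\Psi$ be its Mellin transform. For $|\Re a_j|<\frac1{20}$,
$$E(\mathbf a):=\sum_{q>1}\Psi(q/Q)\big(M_q(\mathbf a)-T_q(\mathbf a)\big)=\frac1{2\pi i}\int_{(3)}\widetilde\Psi(v)\,Q^v\,Z^{\rm err}(\mathbf a,v)\,dv.\tag{8.1}$$

### 8.1 Proof of Theorem 1.2

By Corollary 6.2, the open set $\mathcal C_2$ contains $\{|a_j|\le\rho,\ \frac32+\varepsilon\le v\le3\}$ for some $\rho>0$. Move the contour in (8.1) to $\Re v=\frac32+\varepsilon$. This gives the asymptotic formula. The continuation of $\sum M_q(\mathbf 0)q^{-v}$ follows from Proposition 7.2 and the paragraph after it. ∎

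### 8.2 A bound without logarithms

From now on $k=4$. For $\mathbf z\in\mathbb C^4$, let $A(m;\mathbf z)$ be $A(m)$ with shifts $\mathbf z$, and let $\Delta(\mathbf z)=\prod_{i<j}(z_i-z_j)$.

**Lemma 8.1.** — *Let $f$ be holomorphic for $-\frac14<\Re z_j<2$, with $|f(\mathbf z)|\le(1+|\mathbf z|)^{-C_0}$ for a sufficiently large absolute constant $C_0$. For $\mathbf y\in\mathbb R^4$, put $X=e^{y_1+\dots+y_4}$ and*
$$b_m=\frac1{(2\pi i)^4}\int_{\Re\mathbf z=\mathbf 0}\Delta(\mathbf z)f(\mathbf z)\,e^{\mathbf z\cdot\mathbf y}A(m;\mathbf z)\,d\mathbf z.$$
*Then $\sum_m|b_m|^2(1+m^2/X^2)\ll1$, uniformly in $\mathbf y$.*

*Proof.* A contour shift shows that $b_mm/X$ is given by the same formula, with $f(\mathbf z+1)$ in place of $f(\mathbf z)$. So it suffices to bound $\sum|b_m|^2$ using $f$ only on $|\Re z_j|\le\frac1{30}$.

Move the contours to $\Re z_j=\frac1{30}$ and expand the square. By (7.1),
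$$\sum_mA(m;\mathbf z)A(m;\mathbf z')=\frac{\mathcal A(\mathbf z,\mathbf z')}{\prod_{i,j}(z_i+z_j')},$$
where $\mathcal A$ is moderate for real parts greater than $-\frac1{20}$. Cauchy's determinant identity states that
$$\frac{\Delta(\mathbf z)\Delta(\mathbf z')}{\prod_{i,j}(z_i+z'_j)}=\sum_{\sigma\in S_4}\operatorname{sgn}(\sigma)\prod_i\frac1{z_i+z'_{\sigma(i)}}.$$
After relabelling the $z_j'$, the sum $\sum|b_m|^2$ is therefore a combination of $24$ integrals of the form
$$\iint H(\mathbf z,\mathbf z')\,\frac{e^{\mathbf z\cdot\mathbf y+\mathbf z'\cdot\mathbf y'}}{\prod_i(z_i+z_i')}\,d\mathbf z\,d\mathbf z'=\int_{[0,\infty)^4}\iint H(\mathbf z,\mathbf z')\,e^{\mathbf z\cdot(\mathbf y-\mathbf r)+\mathbf z'\cdot(\mathbf y'-\mathbf r)}\,d\mathbf z\,d\mathbf z'\,d\mathbf r.$$
Here $\mathbf y'$ is a permutation of $\mathbf y$. The function $H$ is holomorphic for real parts in $[-\frac1{30},\frac1{30}]$, with bounded $L^1$ norm on the vertical planes.

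On the right, move $\mathbf z'$ to real part $\mathbf 0$, and each $z_j$ to real part $\pm\frac1{30}$. The inner integral is then $\ll e^{-\|\mathbf y-\mathbf r\|_1/30}$. Its integral over $\mathbf r$ is bounded. ∎

Define
$$V(\mathbf a)=e^{a_1^2+\dots+a_8^2}\,\Delta(\mathbf a)E(\mathbf a),\qquad\widehat V(\mathbf y)=\int_{\mathbb R^8}V(i\mathbf t)\,e^{i\mathbf t\cdot\mathbf y}\,d\mathbf t.$$

**Proposition 8.2.** — *If $\Psi$ is supported in $[\frac12,3]$ and $|\Psi|\le1$, then $\widehat V(\mathbf y)\ll Q^2$, with an absolute implied constant.*

*Proof.* By (7.2), the terms $T_q$ contribute $\ll\sum_{q\le3Q}q\prod_{p\mid q}(1+C/p)\ll Q^2$.

For the terms $M_q$, write $\Delta(\mathbf a)=\Delta(\boldsymbol\alpha)\Delta(\boldsymbol\beta)\Delta_0$, and expand $\Delta_0$ into monomials. For fixed $\chi$ and $t$, formula (1.1) splits each resulting integral into a product of two fourfold integrals. Up to factors of modulus one, each of these has the form
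$$\Theta_\chi=\int_{\Re\mathbf z=\mathbf 0}\Delta(\mathbf z)\,\mathfrak m(\mathbf z-it)\,e^{\sum(z_j-it)^2}e^{\mathbf z\cdot\mathbf y}\prod_{j=1}^4\Lambda(\tfrac12+z_j,\chi)\,d\mathbf z,$$
where $\mathfrak m$ is a monomial and now $\mathbf y\in\mathbb R^4$. By the Cauchy–Schwarz inequality, it suffices to show that
$$\sum_{Q/2\le q\le3Q}{\sum_\chi}^\flat|\Theta_\chi|^2\ll e^{-|t|}Q^2.\tag{8.2}$$

The substitution $\mathbf z\mapsto-\mathbf z$ and the functional equation replace $(\chi,t,\mathbf y)$ by $(\bar\chi,-t,-\mathbf y)$. So we may assume that $\sum y_j\le0$. Move the contours to $\Re z_j=1$ and expand the $L$-functions. This gives
$$\Theta_\chi=(2\pi)^4\sum_mb_m(q)\chi(m).$$
Here $b_m(q)$ is as in Lemma 8.1, with $y_j+\frac12\log(q/\pi)$ in place of $y_j$, and with
$$f(\mathbf z)=\mathfrak m(\mathbf z-it)\,e^{\sum(z_j-it)^2}\prod_j\Gamma(\tfrac14+\tfrac{z_j}2)\ll e^{-|t|}(1+|\mathbf z|)^{-C_0-1}.$$
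In particular, $X\le(q/\pi)^2\le Q^2$.

To remove the dependence of $b_m$ on $q$, regard its argument as a continuous variable, and use
$$|\phi(q)|^2\ll\int_{Q/2}^{3Q}\big(|\phi(r)|^2+|r\phi'(r)|^2\big)\frac{dr}r .$$
The operator $r\,d/dr$ only multiplies $f$ by $\frac12\sum z_j$.

For fixed coefficients, split $m$ into the range $m\le Q^2$ and the ranges $m\asymp2^jQ^2$. Apply the Cauchy–Schwarz inequality with weights $2^j$, and then (3.1). This gives
$$\sum_{q\le3Q}{\sum_\chi}^*\Big|\sum_mb_m\chi(m)\Big|^2\ll Q^2\sum_m|b_m|^2\Big(1+\frac{m^2}{Q^4}\Big).$$
Lemma 8.1 now yields (8.2). ∎

### 8.3 Proof of Theorem 1.1

We may assume that $Q$ is large. Put $\mathcal L=\log Q$ and $\mathcal L_2=\log\log Q$. Let $\Psi$ be supported in $[\frac12,3]$, with $|\Psi|\le1$ and $\Psi^{(j)}\ll_j\mathcal L^{C_1j}$ for a fixed constant $C_1$.

Take $\eta=1/\mathcal L$ in Corollary 6.3, so that $\tau\asymp1/\mathcal L_2$. That corollary and Lemma 7.1 give $P\Delta Z^{\rm err}\ll\mathcal N^C$ for $|\Re a_j|\le\tau/4$ and $\Re v=2+5\eta$. By Lemma 3.2, we have $Z^{\rm err}\ll\mathcal N^C$ on the same line when $|\Re a_j|\le\tau/8$. Moving the contour in (8.1) to this line, we obtain
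$$E(\mathbf a)\ll Q^2\mathcal L^C(1+|\mathbf a|)^C\qquad(|\Re a_j|\le\tau/8).$$
Now shift the contours defining $\widehat V$, and combine the result with Proposition 8.2:
$$\widehat V(\mathbf y)\ll Q^2\min\big(1,\ \mathcal L^Ce^{-\tau\|\mathbf y\|_1/8}\big).$$

For $|a_j|\le\mathcal L_2^{-2}$, Fourier inversion gives
$$V(\mathbf a)=(2\pi)^{-8}\int_{\mathbb R^8}\widehat V(\mathbf y)\,e^{-\mathbf a\cdot\mathbf y}\,d\mathbf y.$$
Let $C_2$ be a large constant. The range $\|\mathbf y\|_1>C_2\mathcal L_2^2$ contributes $O(Q^2)$. In the remaining range, $e^{-\mathbf a\cdot\mathbf y}$ is bounded and the volume is $O(\mathcal L_2^{16})$. Hence $\Delta(\mathbf a)E(\mathbf a)\ll Q^2\mathcal L_2^{16}$ on this polydisc.

Since $\Delta$ has degree $28$, Lemma 3.2 with $r=\mathcal L_2^{-2}$ gives
$$E(\mathbf 0)\ll Q^2\mathcal L_2^{72}.\tag{8.3}$$

Finally, choose such functions $\Psi_-\le\mathbf 1_{(1,2]}\le\Psi_+$, which differ only within $\mathcal L^{-C_1}$ of the points $1$ and $2$. By (7.3), if $C_1$ is large, both $\sum\Psi_\pm(q/Q)T_q(\mathbf 0)$ differ from $\sum_{Q<q\le2Q}T_q(\mathbf 0)$ by $O(Q^2)$. As $M_q(\mathbf 0)\ge0$, it follows from (8.3) that
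$$\sum_{Q<q\le2Q}\big(M_q(\mathbf 0)-T_q(\mathbf 0)\big)\ll Q^2(\log\log Q)^{72}.$$
Summing over dyadic ranges and using (1.3) completes the proof. ∎
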